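\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, booktabs}

\renewcommand\labelenumi{(\roman{enumi})}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{definition}{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\newcommand{\sym}[1]{{\rm S}_{#1}}
\newcommand{\alt}[1]{{\rm A}_{#1}}
\newcommand{\cyc}[1]{{\rm C}_{#1}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\tG}{\widetilde{\mathbf{G}}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cC}{\mathcal{C}}

\title{The swap graph of a finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
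Given a $d$-generated group $G$, the swap graph has the generating $d$-tuples of $G$ as vertices, two of them being adjacent when they differ in one entry. Tennant and Turner conjectured in 1992 that this graph is connected. Roman'kov found an infinite counterexample, while for finite groups the conjecture has been verified when $d$ is not minimal and when $G$ is soluble. We prove it for all finite groups and all $d$. The main new ingredient for $d\ge3$ is that each coset of a non-abelian finite simple group $S$ in $\Aut(S)$ contains an $S$-class invariant under the full stabiliser of that coset.
\end{abstract}

\maketitle

\section{Introduction}

Write $d(G)$ for the least size of a generating set of a finitely generated group $G$. The exchange lemma of linear algebra allows one to pass between any two bases of a vector space by altering one vector at a time. It is natural to ask whether generating sets of groups behave in the same way. Nielsen transformations are too restrictive for the purpose, as they do not even connect the generating pairs of $\cyc5\times\cyc5$. Tennant and Turner \cite{TT} therefore allowed an entry to be replaced by any element at all, provided that the new tuple still generates.

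\begin{definition}
For $d\ge d(G)$, the {\rm swap graph} $\Sigma_d(G)$ has the ordered generating $d$-tuples of $G$ as vertices. Two tuples are adjacent if they differ in exactly one entry.
\end{definition}

They conjectured that swap graphs are always connected. Roman'kov \cite{Rom} showed that the free metabelian group of rank $3$ is a counterexample, and attention has since turned to finite groups.

\begin{conjecture}[Swap Conjecture]\label{cnj:swap}
If $G$ is a finite group and $d\ge d(G)$, then $\Sigma_d(G)$ is connected.
\end{conjecture}

Crestani and Lucchini \cite{CL1} prove this for $d>d(G)$ and for certain soluble groups, and Di Summa and Lucchini \cite{DSL} complete the soluble case; see \cite{AL} for an overview. When $d=2$, the conjecture says that the generating graph of $G$ is connected once its isolated vertices are deleted. This has been established for direct powers of simple groups \cite{CL2}, for groups with all proper quotients cyclic \cite{BGH}, and for sufficiently large almost simple groups \cite{LN}. For $d\ge3$, the closest earlier result is the theorem of Lucchini and Nemmi \cite{LN} that the \textsl{rank graph} is connected. In effect, it joins two generating tuples by steps which retain one entry, whereas Conjecture~\ref{cnj:swap} asks for steps which retain $d-1$.

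\subsection{Connectedness of swap graphs}

Our main result settles the conjecture.

\begin{theorem}\label{thm:main}
Let $G$ be a finite group. Then $\Sigma_d(G)$ is connected for every $d\ge d(G)$.
\end{theorem}

Part (ii) of the next result was conjectured by Acciarri and Lucchini \cite{AL}. Part (iii) is a profinite counterpart of Nielsen's theorem on automorphisms of free groups.

\begin{corollary}\label{corr:main}
Let $G$ be a finite group.
\begin{enumerate}
\item Any two generating sets of size $d(G)$ are joined by a sequence of such sets, each obtained from the last by exchanging one element.
\item Let $a,b\ge1$ with $a+b\ge d(G)$, and join a member of $G^a$ to a member of $G^b$ when together they generate $G$. The non-isolated vertices of this graph lie in one component.
\item The automorphism group of the free profinite group on $x_1,\dots,x_d$ is topologically generated by the automorphisms fixing all but one of the $x_i$.
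\end{enumerate}
\end{corollary}

The approach has parallels in work of Lee and Pisani \cite{LP}, who take the bases of minimum size for a permutation group as the edges of a hypergraph. They move one vertex of an edge using the pointwise stabiliser of the others, and show that local moves with overlapping supports generate a large alternating group. They also use the fact that, at extremal parameters, a base is forced to realise nearly every available pattern. Now a generating tuple is a base for $\Aut(G)$ acting on $G$. We pass to a cover of $G$ in which a generating tuple must realise each pattern exactly once, and show that the one-vertex moves generate a full wreath product of automorphisms. In the setting of generation, this wreath product was used earlier in \cite{CL2,LN}, and \S\ref{sec:crown} owes much to those papers.

\subsection{Invariant classes}

To generate the base group of the wreath product, we need automorphisms which fix $d-1$ generators simultaneously. For one generator, Lucchini and Nemmi obtain such automorphisms from the theorem of Costantini, Lucchini and Nemmi \cite{CLN} that abelian subgroups of $\Out(S)$ are images of abelian subgroups of $\Aut(S)$. This does not suffice when $d\ge3$, since the generators need not commute modulo the socle. We prove the following instead.

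\begin{theorem}\label{thm:class}
Let $S$ be a non-abelian finite simple group. Every $\bar g\in\Out(S)$ has a preimage $g\in\Aut(S)$ such that $C_{\Aut(S)}(g)$ maps onto $C_{\Out(S)}(\bar g)$.
\end{theorem}

Equivalently, the coset $\bar g$ contains an $S$-class invariant under $C_{\Out(S)}(\bar g)$. Both theorems depend on the classification of finite simple groups.

\subsection{Organisation}

Notation and quoted results are collected in \S\ref{sec:prelim}. Theorem~\ref{thm:class} is proved in \S\ref{sec:class}. In \S\ref{sec:mono} we establish two properties of groups with a unique minimal normal subgroup, and in \S\ref{sec:conn} we deduce Theorem~\ref{thm:main} and its corollary.

\section{Preliminaries}\label{sec:prelim}

Groups are finite unless they are described as algebraic or profinite, and actions are on the right. The letter $S$ always denotes a non-abelian simple group, identified with its inner automorphism group. Bars denote images in $\Out(S)$, whose elements we also regard as cosets. An automorphism $g$ of $S$ is \textsl{split} if $\gen g\cap S=1$, that is, if $|g|=|\bar g|$.

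Theorem~\ref{thm:main} is trivial for $d=1$, so we fix $d\ge2$ and write $\Sigma(G)$ for $\Sigma_d(G)$. A \textsl{swap} is a move along an edge. If $N\unlhd G$ and $\xi$ is a vertex of $\Sigma(G/N)$, the \textsl{fibre} over $\xi$ is the set of vertices of $\Sigma(G)$ mapping to $\xi$.

\subsection{Basic results}

The first lemma is the well-known relative form of a result of Gasch\"utz \cite{Gas}.

\begin{lemma}\label{lem:gas}
Let $N\unlhd G$ and $X\subseteq G$, and suppose $\gen{X,g_1,\dots,g_k}N=G$. The number of $(n_1,\dots,n_k)\in N^k$ with $\gen{X,g_1n_1,\dots,g_kn_k}=G$ depends only on $G$, $N$, $X$ and $k$.
\end{lemma}

\begin{proof}
A subgroup $H\supseteq X$ contains $|H\cap N|^k$ of the tuples $(g_in_i)$ if $HN=G$, and none otherwise. Now apply M\"obius inversion.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $d\ge d(G)$ and $N\unlhd G$.
\begin{enumerate}
\item The fibres over the vertices of $\Sigma(G/N)$ are non-empty and of equal size. If $\Sigma(G)$ is connected, then so is $\Sigma(G/N)$.
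\item If $\Sigma(G/N)$ is connected, every component of $\Sigma(G)$ meets every fibre.
\item Inner automorphisms of $G$ stabilise every component of $\Sigma(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma~\ref{lem:gas} with $X=\emptyset$. Taking $X$ to consist of $d-1$ entries of a vertex shows that swaps in $G/N$ lift to $G$, which gives (ii). For (iii), a vertex $(g_1,\dots,g_d)$ can be conjugated by $g_k$ one entry at a time. Hence each $g_k$ stabilises its component.
\end{proof}

\subsection{Simple groups}

We shall quote the following results.

\begin{theorem}\label{thm:quoted}
Let $S$ be a non-abelian simple group and $S\le X\le\Aut(S)$.
\begin{enumerate}
\item {\rm\cite[Theorem 1]{BGH}} If $X/S$ is cyclic and $u,v\in X\setminus\{1\}$, then $\gen{u,w}=\gen{v,w}=X$ for some $w\in X$.
\item {\rm\cite{DVL1,MQR}} Independent uniformly random elements of two given cosets of $S$ in $\Aut(S)$ generate a group containing $S$ with probability at least $53/90$.
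\item {\rm\cite{CLN}} If $X/S$ is abelian, then $X=SB$ for an abelian subgroup $B$.
\item {\rm\cite{Row}} Every automorphism of $S$ fixes a non-identity element.
\item {\rm\cite[\S9]{FG}, \cite[Lemma 4.8]{Faw}} The group $X$ has at most $|X|^{0.41}$ conjugacy classes, and $|\Out(S)|^3<|S|$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:roots}
We have $|\Out(S)|\le|S|/30$. The number $\rho(g)$ of square roots in $\Aut(S)$ of any $g\in\Aut(S)$ is less than $5|S|/9$.
\end{lemma}

\begin{proof}
The first claim is clear for $\alt5$, and follows from Theorem~\ref{thm:quoted}(v) for $|S|\ge168$. Put $Y=\Aut(S)$. The Frobenius--Schur formula and the Cauchy--Schwarz inequality give $\rho(g)\le\sum_\chi\chi(1)\le|Y|^{0.705}$. If $|S|\ge18000$, then $|Y|^{0.705}<|S|^{0.94}<5|S|/9$. For smaller groups, either $|\Out(S)|\le2$, or $|\Out(S)|\le4$ and $|S|\ge360$, or $S={\rm PSL}_2(27)$. In each case $|\Out(S)|^{0.705}<\frac59|S|^{0.295}$, as required.
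\end{proof}

\subsection{Groups of Lie type}\label{sec:lie}

The facts in this subsection can be found in \cite[\S2.5]{GLS}. Suppose that $\Out(S)$ is not cyclic, and regard $\alt6$ as ${\rm PSL}_2(9)$. Then $S$ is of Lie type over $\mathbb F_q$, where $q=p^f$, and its type is $A_{r-1}^\pm$, $D_r^\pm$ ($r\ge4$), $E_6^\pm$, $B_r$, $C_r$ or $E_7$.

Let $\tG\to\bG$ be the isogeny from the simply connected to the adjoint algebraic group over $\overline{\mathbb F}_p$, with kernel $Z$. Let $\varphi$ be the standard $p$-power Frobenius map and $\Gamma$ the group of standard graph automorphisms. If $S$ is twisted, we take $\Gamma=\gen\gamma$ of order $2$. Then $S$ is the image of $\tG^F$, where $F=\varphi^f$ or $\varphi^f\gamma$. View $\tE=\gen\varphi\times\Gamma$ as a group of automorphisms of the abstract groups $\tG$ and $\bG$, and put $E=\tE/\gen F$. Then
\[
\Aut(S)=\bG^F{:}E,\qquad \Out(S)=D{:}E,
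\]
where $D=\bG^F/S$ has order prime to $p$. The subgroup $O=D\Gamma$ is normal in $\Out(S)$ with cyclic quotient. The possibilities are as follows.
\begin{itemize}
\item In types $A_1$, $B_r$, $C_r$ and $E_7$, we have $|D|=2$ and $\Gamma=1$, and $q$ is an odd square.
\item In types $A_{r-1}^\epsilon$ ($r\ge3$) and $E_6^\epsilon$, the group $D$ is cyclic of order $(r,q-\epsilon)$ or $(3,q-\epsilon)$, and $\Gamma=\gen\gamma$ inverts it.
\item In type $D_r^\pm$, either $\Out(S)$ is abelian and $O\le\cyc2^2$, or $\Out(S)=O\times\gen\psi$. In the latter case either $D=1$ and $O=\sym3$, or $|D|=4$ and $O$ is $\sym4$ or dihedral of order $8$. The symmetric groups occur only in type $D_4^+$, and $\psi=\varphi$ when $r$ is even.
\end{itemize}

Each automorphism of $S$ is induced by an element of $\bG{:}\tE$ commuting with $F$. Those lying over $O$ are induced by algebraic automorphisms. If two automorphisms of $S$ commute, so do these extensions, because $\bG^F{:}\Gamma$ acts faithfully on $S$. We use the Lang--Steinberg theorem freely, together with Steinberg's theorem that semisimple elements of a simply connected group have connected centralisers \cite{St}.

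\section{Invariant classes}\label{sec:class}

Retain the notation of \S\ref{sec:lie}. Call a semisimple class $\cC$ of $\bG$ \textsl{full} if its preimage $\widetilde\cC$ in $\tG$ is a single class. Equivalently, the centraliser in $\bG$ of a member of $\cC$ has $|Z|$ components. The proof of the next lemma is a variant of Shintani descent.

\begin{lemma}\label{lem:lang}
Let $\sigma\in\tE$ satisfy $\sigma^j=F$ with $j\ge1$, and let $\cC$ be a $\sigma$-stable full class. If $\bar g\in\Out(S)$ has the same image in $E$ as $\sigma$, then $\{g\in\bar g: g^{-j}\in\cC\}$ is a single $S$-class.
\end{lemma}

\begin{proof}
We work in $\tG{:}\tE$. Choose $x_0\in\tG\sigma$ whose image in $\bG\sigma$ commutes with $F$ and induces a member of $\bar g$. Then $F^{x_0}=Fz$ for some $z\in Z$, and
\[
X=\{x\in\tG\sigma: F^x=Fz\}=\tG^Fx_0
\]
maps onto the coset $\bar g$. For $x\in X$ put $t(x)=x^{-j}F\in\tG$, so that $t(x)^x=t(x)z$. If $x$ induces $g$, then $t(x)$ maps to $g^{-j}\in\bG^F$. It thus suffices to show that the $x\in X$ with $t(x)\in\widetilde\cC$ form a single $\tG^F$-class.

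Take $t\in\widetilde\cC$. As $t^\sigma$ and $tz$ both lie in $\widetilde\cC$, there is $x\in\tG\sigma$ with $t^x=tz$. The element $y=x^jt\in\tG F$ satisfies $y^x=yz$. By Lang--Steinberg, $y^h=F$ for some $h\in\tG$. Then $x^h\in X$ and $t(x^h)=t^h$, which proves existence.

Now suppose that $x,x'\in X$, and that $t=t(x)$ and $t(x')$ lie in $\widetilde\cC$. Choose $h\in\tG$ with $t(x')^h=t$. Both $x$ and $(x')^h$ conjugate $t$ to $tz$, so $(x')^h\in Hx$, where $H=C_{\tG}(t)$. The group $H$ is connected, and $x$ acts on it as a Steinberg endomorphism. We may therefore multiply $h$ by an element of $H$ to get $(x')^h=x$. Then $F^h=((x')^jt(x'))^h=x^jt=F$, so $h\in\tG^F$.
\end{proof}

\begin{table}[ht]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lp{7.8cm}l}
\toprule
Type & Description & Order\\ \midrule
$A_{r-1}$ & eigenvalues the $r'$th roots of unity, each $r/r'$ times & $r'$\\
$D_r$, $p\ne2$ & eigenvalues $\pm1$ twice each, the primitive $8$th roots of unity once each, and $\pm i$ each $r-4$ times & $8$\\
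$D_4$, $p\ne2$ & eigenvalues $\pm1$, four times each & $2$\\
$E_6$, $p\ne3$ & centraliser of type $A_2^3.3$ & $3$\\
\bottomrule
\end{tabular}
\medskip
\caption{Some full classes. Here $r'$ is the $p'$-part of $r$ and $i^2=-1$.}\label{tbl:full}
\end{table}

The classes in Table~\ref{tbl:full} are full. In the first row, multiplication by $Z$ preserves the eigenvalues. In the next two, a representative $s\in{\rm SO}_{2r}$ is conjugate to $-s$, and its centraliser has two components, with $-1$ in the identity component. Its image in $\bG$ therefore has a centraliser with four components. For the last row, see \cite[Table 4.7.1]{GLS}.

The first two classes are stable under $\varphi$ and the usual involutory graph automorphism, by inspection of eigenvalues. The last two are determined by their orders and centraliser types, so they are stable under $\tE$.

\begin{proof}[Proof of Theorem~\ref{thm:class}]
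If $C_{\Out(S)}(\bar g)$ is abelian, apply Theorem~\ref{thm:quoted}(iii). Assume it is not. If $D=1$ we may take $g\in E$, so assume also that $D\neq1$. Then $S$ has type $A_{r-1}^\pm$ ($r\ge3$), $D_r^\pm$ or $E_6^\pm$, and Table~\ref{tbl:full} provides an $\tE$-stable full class $\cC$.

Every $h\in O\setminus D$ has an abelian centraliser in $\Out(S)$. This is clear in type $D_r^\pm$. In the other types $|C_D(h)|\le2$, so $C_O(h)=\gen hC_D(h)$ is central in $C_{\Out(S)}(h)$, with cyclic quotient. Hence no power of $\bar g$ lies in $O\setminus D$, and the image $e$ of $\bar g$ in $E$ satisfies $\gen e\cap\Gamma=1$.

Let $j=|e|$. We may replace $\bar g$ by another generator of $\gen{\bar g}$, and so assume that $e$ is the image of some $\sigma\in\varphi^{f/j}\Gamma$. Since $\sigma^j\in\gen F\cap\varphi^f\Gamma$, we have $\sigma^j=F$. The $S$-class given by Lemma~\ref{lem:lang} is invariant under $C_{\Out(S)}(\bar g)$, because all automorphisms of $S$ preserve $\cC\cap\bG^F$.
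\end{proof}

\begin{corollary}\label{corr:class}
Let $A=S_1\times\dots\times S_n$ with each $S_i\cong S$. Every $\bar c\in\Out(A)$ has a preimage $c$ such that $C_{\Aut(A)}(c)$ maps onto $C_{\Out(A)}(\bar c)$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:class}, we can choose an $S_i$-class in each coset of $S_i$ in $\Aut(S_i)$ so that all isomorphisms $S_i\to S_j$ carry chosen classes to chosen classes. Let $\ell_i$ be the length of the $\bar c$-cycle containing $S_i$. The $A$-classes in $\bar c$ are parametrised by the $S_i$-classes of $c^{\ell_i}|_{S_i}$, with one $i$ from each cycle. So the elements $c\in\bar c$ for which all these classes are chosen form one $A$-class. It is invariant under $C_{\Out(A)}(\bar c)$.
\end{proof}

We also need some invariant classes of non-split elements.

\begin{lemma}\label{lem:nonsplit}
Let $S$ be as in \S\ref{sec:lie}, of type $A_{r-1}^\pm$ $(r\ge3)$ or $D_r^\pm$. Let $1\ne\bar x\in O$, and let $\bar c\in\Out(S)$ commute with $\bar x$. Suppose that
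\begin{enumerate}
\item $\bar x\in D$, with $|\bar x|<|D|$ in type $A_{r-1}^\pm$; or
\item $\bar x$ is an involution outside $D$, and $|D|$ is even.
\end{enumerate}
Then some $c\in\bar c$ commutes with a non-split $a\in\bar x$.
\end{lemma}

\begin{proof}
For (i), apply Lemma~\ref{lem:lang} with $\sigma=F$ to a class from the first two rows of Table~\ref{tbl:full}. Its members have order greater than $|\bar x|$. In type $D_4^+$, we first conjugate by triality so that $C_{\Out(S)}(\bar x)=D\gen\gamma\times\gen\varphi$.

For (ii), note that $p$ is odd. Choose commuting $a\in\bar x$ and $c\in\bar c$ by Theorem~\ref{thm:quoted}(iii). We may assume that $a$ is split, and thus a graph involution. Its centraliser in $\tG$ is described by \cite[Table 4.3.1]{GLS}.

In type $A_{r-1}$ this centraliser is $H={\rm SO}_r$ or ${\rm Sp}_r$, where $r\ge4$ is even. Let $\mathcal U$ be the $H$-class with eigenvalues $i,-i,1,\dots,1$. In type $D_r$ it has simply connected cover $H={\rm Spin}_k\times{\rm Spin}_{2r-k}$, with $k\ge r$ odd. Let $\mathcal U$ be the class of the element with component $\alpha^\vee(i)$, for a long root $\alpha$, in each factor isomorphic to ${\rm Spin}_k$, and trivial component in any other factor.

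In both cases $\mathcal U$ is stable under $F$ and $c$, and its members have connected centralisers in $H$. Their images in $\bG$ have order $4$, as the natural module shows. Thus $\mathcal U^F$ is a single $H^F$-class, and it is $c$-stable. Now $H^F$ maps into $C_S(a)$. After multiplying $c$ by an element of $C_S(a)$, we may therefore assume that $c$ centralises some $u\in C_S(a)$ of order $4$. Then $au$ is non-split and commutes with $c$.
\end{proof}

\section{Monolithic groups}\label{sec:mono}

In this section $L$ is a group with $d(L)\le d$ whose unique minimal normal subgroup is $A=S_1\times\dots\times S_n$, where each $S_i\cong S$. We regard $L$ as a subgroup of $\Aut(A)$ and put
\[
C=\{c\in\Aut(A):[L,c]\le A\}.
\]
This is the group of automorphisms of $L$ acting trivially on $L/A$. It acts semiregularly on the fibre $\Omega_\xi$ over any vertex $\xi$ of $\Sigma(L/A)$. A \textsl{stem} is a $(d-1)$-tuple $\ba$ such that $(\ba,b)$ generates $L$ for some $b$, which we call a \textsl{completion} of $\ba$.

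\begin{proposition}\label{prop:mono}
The following hold.
\begin{enumerate}
\item For some $\xi$, any two members of $\Omega_\xi$ are joined inside $\Omega_\xi$ by a sequence of swaps and conjugations by elements of $A$.
\item The group $C$ is generated by $A$ and the centralisers in $C$ of stems.
\end{enumerate}
\end{proposition}

We treat the case $n\ge2$ first, and then each part separately for $n=1$.

\subsection{Non-simple socles}

The division into complements and diagonal subgroups below is the standard one \cite{AS}. It is used in a similar way by Detomi and Lucchini \cite{DL} to bound generation probabilities.

\begin{lemma}\label{lem:wreath}
Proposition~\ref{prop:mono} holds when $n\ge2$.
\end{lemma}

\begin{proof}
Let $P\le\sym n$ be the transitive group induced by $L$ on the factors. For a generating tuple $(x_1,\dots,x_d)$ of $L$, let $\nu$ be the number of orbits of $\gen{x_1,\dots,x_{d-1}}$ on $\{1,\dots,n\}$. Consider the Schreier graph with an edge $i\to i^{x_k}$ of colour $k$ for each $i$ and $k$.

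We can arrange that $\nu\le(n+2)/3$. If $d\ge3$, some colour occurs at most $(n-1)/3$ times in a given spanning tree, and we make it the last colour. If $d=2$, Ree's inequality \cite{Ree} says that $x_1$, $x_2$ and $x_1x_2$ have at most $n+2$ cycles in total, and each of them belongs to a generating pair.

For $n\in\{2,4\}$ we choose more carefully, using the fact that generating tuples of $P$ lift to $L$. If $n=4$ and $P$ contains a $4$-cycle, let $x_1$ induce one. Otherwise $P$ is $\cyc2$, $\cyc2^2$ or $\alt4$, and we let $x_1$ induce a fixed-point-free involution. We call this last situation \textsl{exceptional}. Put $\xi=(x_1A,\dots,x_dA)$.

A lift $(a_1,\dots,a_d)$ of $\xi$ labels the edge $i\to i^{x_k}$ with the isomorphism between factors induced by $a_k$. Choosing a lift amounts to choosing every label independently from a coset of $S$. Fix a spanning forest for the edges of colours less than $d$. In the exceptional case, let it contain one edge from each cycle of $x_1$. Call $\ba\in x_1A\times\dots\times x_{d-1}A$ \textsl{reduced} if it agrees with $(x_1,\dots,x_{d-1})$ on this forest. Every such $\ba$ is $A$-conjugate to a reduced tuple.

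Let $b\in x_dA$ be uniformly random. Extend the forest to a spanning tree using $\nu-1$ edges of colour $d$. Each of the other $n-\nu+1$ edges of colour $d$ defines a closed walk at the vertex $1$, and hence an automorphism of $S_1$. These automorphisms are the same for all reduced $\ba$, and are induced by elements of $H=\gen{\ba,b}$. Given the labels on the tree, they are independent and uniform in their cosets. Let $\mathcal E$ be the event that they generate a group containing $S_1$. By Theorem~\ref{thm:quoted}(ii),
\begin{equation}\label{eq:E}
\Pr(\mathcal E\text{ fails})\le(37/90)^{\lfloor(n-\nu+1)/2\rfloor}.
\end{equation}

For reduced $\ba$, let $\beta(\ba)$ be the probability that $\mathcal E$ holds but $H\ne L$. On this event, either $H\cap A=1$ or $H\cap A$ is a proper subdirect product of the $S_i$. We estimate the two contributions in turn.

\smallskip
\textsl{Complements.} Suppose $H\cap A=1$. The action of $N_H(S_1)$ on $S_1$ gives a homomorphism from $R=N_L(S_1)/A$ to $\Aut(S_1)$ whose image contains $S_1$. This homomorphism determines the product of the labels along every closed walk at $1$, so it determines $(\ba,b)$ up to $A$-conjugacy. Its kernel is the centraliser of a non-abelian chief factor of $R$.

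As $\Out(S)$ is soluble, $R$ is an extension of a soluble group by a subgroup of $\sym{n-1}$. Hence $n\ge6$, and there are at most $n^2$ possible kernels. Each belongs to at most $|\Aut(S)|$ such homomorphisms. An $A$-class of tuples has at most $|C_A(\ba)|\le|S|^\nu$ members beginning with $\ba$. By Lemma~\ref{lem:roots} and the bound on $\nu$, the contribution to $\beta(\ba)$ is at most
\[
n^2|\Aut(S)||S|^{\nu-n}\le\frac{n^2}{30\cdot60^{\,n-\nu-2}}<10^{-3}.
\]

\textsl{Diagonal subgroups.} Otherwise $H\cap A$ is a product of full diagonal subgroups over the blocks of a $P$-invariant partition. Refining this partition, we see that $H$ normalises such a product $\Delta$ over a minimal block system $\mathcal B$, with blocks of size $t\ge2$. We allow $t=n$. There are at most $n-1$ minimal block systems.

The $A$-class of $\Delta$ is $L$-invariant. It is specified by the isomorphisms $S_i\to S_j$ which $\Delta$ defines within blocks, taken modulo inner automorphisms. The stabiliser of a block acts primitively on it, so one of these isomorphisms determines the rest. Hence there are at most $|\Out(S)|$ invariant classes for each $\mathcal B$. Moreover $N_A(\Delta)=\Delta$, so $b$ normalises a given $\Delta$ with probability at most $|S|^{n/t-n}$.

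We count the $\Delta$ in one class that are normalised by $\gen\ba$. Such a group is determined by its components on one block $B$ from each $\gen\ba$-orbit on $\mathcal B$. Let the stabiliser $T$ of $B$ in $\gen\ba$ have $\nu_B$ orbits on $B$, and fix $i\in B$. Then $T$ is generated by $T_i$ and $k\le\lfloor\log_2|i^T|\rfloor\le t/2$ further elements. Identify the component of $\Delta$ on $B$ with $S_i$ by projection. The action of $T$ on it extends the given action of $T_i$ and is prescribed modulo inner automorphisms, which leaves at most $|S|^k$ possibilities. The component is determined by this action and one isomorphism $S_i\to S_j$ for each other $T$-orbit. So there are at most $|S|^{k+\nu_B-1}$ choices for it.

If the orbit of $B$ contains $\lambda$ blocks, then
\[
\lambda(t-1)-(k+\nu_B-1)\ge\lambda t/2-\nu_B .
\]
Summing over orbits, we find that $\mathcal B$ contributes at most $|\Out(S)||S|^{-e}$ to $\beta(\ba)$, where $e=\lceil n/2-\nu\rceil$.

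\smallskip
\textsl{Common completions.} Suppose we are not in the exceptional case. Then $e\ge\max\{1,(n-4)/6\}$, and
\[
\beta(\ba)\le\frac{n-1}{30\cdot60^{\,e-1}}+10^{-3}.
\]
For $n\le4$ this gives $\beta(\ba)<0.11$, while \eqref{eq:E} is less than $0.42$. For $n\ge5$ it gives $\beta(\ba)<0.31$, while \eqref{eq:E} is less than $0.17$. Thus
\begin{equation}\label{eq:sum}
\Pr(\mathcal E\text{ fails})+\beta(\ba)+\beta(\ba')<1
\end{equation}
for all reduced $\ba$ and $\ba'$, which therefore have a common completion in $x_dA$.

In the exceptional case there are no complements to consider, and we count the $\Delta$ normalised by the first entry $a_1$ alone. There are at most $n-2$ minimal systems other than the partition into cycles of $x_1$. The count above, applied to $\gen{a_1}$, shows that each contributes at most $|\Out(S)|/|S|\le1/30$.

On a cycle $\{i,j\}$, let $a_1$ have labels $\alpha\colon S_i\to S_j$ and $\alpha'\colon S_j\to S_i$. It normalises the graph of $\theta\colon S_i\to S_j$ if and only if $(\theta\alpha')^2=\alpha\alpha'$. The partition into cycles thus contributes at most the product over the cycles of $\rho(\alpha\alpha')/|S|$. By Lemma~\ref{lem:roots},
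\[
\beta(\ba)<(5/9)^{n/2}+(n-2)/30 .
\]
The average of $\rho$ over a coset of $S$ is at most $|\Out(S)|$. Choosing the labels outside the forest suitably, we obtain $a_1^*\in x_1A$ such that $\beta(\ba')\le(n-1)/30$ for all reduced $\ba'$ beginning with $a_1^*$, and such tuples exist. Now $\frac{37}{90}+\frac59+\frac1{30}=1$ and $\frac{37}{90}+\frac{25}{81}+\frac5{30}<1$. So \eqref{eq:sum} holds whenever $\ba'$ begins with $a_1^*$.

\smallskip
Given a member of $\Omega_\xi$, conjugate it so that its stem is reduced. We can change this stem one entry at a time into a fixed reduced tuple, which in the exceptional case begins with $a_1^*$. Change the first entry first, and before each change swap the last entry for a common completion. This proves (i).

It also shows that every member of $x_1A\times\dots\times x_{d-1}A$ is a stem. By Corollary~\ref{corr:class}, each coset of $A$ in $C$ contains an element $c$ with $C_L(c)A=L$. Such an element centralises a stem, proving (ii).
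\end{proof}

\subsection{Fibres in almost simple groups}

From now until the end of \S\ref{sec:mono}, let $A=S$ and $Q=L/S$.

\begin{lemma}\label{lem:coprime}
Let $S$ be as in \S\ref{sec:lie} and $1\ne\bar x\in O$, with $\bar x\in D$ if $S$ is twisted. If $a\in\bar x$ is split, then $C_S(a)$ contains a non-identity element of order coprime to $|a|$.
\end{lemma}

\begin{proof}
Note that $|a|\le4$ unless $S$ has type $A_{r-1}^\pm$ and $\bar x\in D$.

If $p$ divides $|a|$, then $S$ is untwisted and $a$ is a graph automorphism of order $p\in\{2,3\}$. By \cite[Proposition 4.9.2]{GLS} and \cite[\S8]{ASe}, the group $C_S(a)$ has a section ${\rm PSL}_2(q)$, so it is not a $p$-group.

Otherwise $C_{\bG}(a)^\circ$ is reductive and $F$-stable. If it is not a torus, it contains an element of $S$ of order $p$. So assume that it is a torus. We claim that $S$ has type $A_{r-1}^\epsilon$ and $\bar x\in D$. For $|a|\le3$ this follows from \cite[Tables 4.3.1 and 4.7.1]{GLS}. The only other case to exclude is $|a|=4$ in type $D_r^\pm$. There $a$ lifts to an isometry with at most four eigenvalues. As the connected centraliser is a torus, $\pm1$ have multiplicity at most $2$ and the other eigenvalues are simple, contradicting $2r\ge8$.

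Thus $a$ lifts to an element $\hat a\in{\rm GL}_r^\epsilon(q)$ with distinct eigenvalues. Since $\hat a^{|a|}$ is scalar and $|a|$ divides $(r,q-\epsilon)$, we have $|a|=r$, and $\hat a$ has characteristic polynomial $T^r-\mu$. Let $M$ be the group of scalars, of order $q-\epsilon$. Then $\det\hat a=(-1)^{r-1}\mu$ has order $r$ in $M/M^r$. Let $k$ be the order of $\mu$ in $M/M^r$. If $r$ is odd or $4$ divides $q-\epsilon$, then $k=r$. Otherwise $k=r/2$ is odd, and $k\ge3$ because $q$ is a square in type $A_1$.

The map $\lambda\mapsto\lambda^{\epsilon q}$ permutes the eigenvalues of $\hat a$ in cycles of length $k$. So $\hat a$ centralises a cyclic subgroup of order $q^k-\epsilon^k$. Put $N=(q^k-\epsilon^k)/(q-\epsilon)$. Since $k$ is odd or $4$ divides $q-\epsilon$, each prime divisor of $q-\epsilon$ divides $N$ and $k$ to the same power. Hence $N/k$ is an integer coprime to $q-\epsilon$. Also $N>k$, as ${\rm PSU}_3(2)$ is not simple. An element whose order is a prime divisor of $N/k$ has the required image in $S$.
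\end{proof}

\begin{lemma}\label{lem:asfibre}
Proposition~\ref{prop:mono}(i) holds when $n=1$.
\end{lemma}

\begin{proof}
Euclid's algorithm, applied to two entries, moves the first entry of a generating tuple into any given normal subgroup with cyclic quotient. We may therefore choose $\xi=(\bar x_1,\dots,\bar x_d)$ so that $\bar x_1=1$ or $\bar x_1$ satisfies the hypotheses of Lemma~\ref{lem:coprime}.

Every $a\in\bar x_1$ is a power of a non-split element of $\bar x_1$. Indeed, if $a\neq1$ is split, take $au$ with $u$ as in Lemma~\ref{lem:coprime}; the other cases are trivial. So it suffices to join two tuples $(a_i),(a_i')\in\Omega_\xi$ whose first entries are non-split.

Choose non-identity $u\in\gen{a_1}\cap S$ and $u'\in\gen{a_1'}\cap S$. By Theorem~\ref{thm:quoted}(i), there is $w$ with $\gen{u,w}=\gen{u',w}=\gen{S,a_2}$. Replacing $w$ by another generator of $\gen w$, we may assume that $w\in\bar x_2$. Now swap $a_2$ for $w$, then $a_i$ for $a_i'$ for each $i\ge3$, then $a_1$ for $a_1'$, and finally $w$ for $a_2'$.
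\end{proof}

\subsection{Centralisers in almost simple groups}

The following lemma completes the proof of Proposition~\ref{prop:mono}.

\begin{lemma}\label{lem:ascent}
Proposition~\ref{prop:mono}(ii) holds when $n=1$.
\end{lemma}

\begin{proof}
Put $\overline C=C/S=C_{\Out(S)}(Q)$. Call $\bar c\in\overline C$ \textsl{good} if some $c\in\bar c$ centralises a stem. We must show that the good elements generate $\overline C$.

Let $(\bar x_1,\dots,\bar x_d)$ generate $Q$, and let $a_i\in\bar x_i$ for $i<d$. By Theorem~\ref{thm:quoted}(i), the tuple $(a_1,\dots,a_{d-1})$ is a stem if the group it generates meets $\gen{S,x_d}$ non-trivially. In particular, it is a stem if $a_1$ is non-split.

By Theorem~\ref{thm:class}, each $\bar c\in\overline C$ contains an element $c$ with $C_L(c)S=L$, so we may choose the $a_i$ in $C_L(c)$. If $d>d(Q)$, we can take $\bar x_1=1$ and $a_1\ne1$ by Theorem~\ref{thm:quoted}(iv), and $\bar c$ is good. It is also good if $\gen{\bar x_1,\dots,\bar x_{d-1}}$ meets $\gen{\bar x_d}$ non-trivially. We therefore assume that $d=d(Q)$ and
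\begin{equation}\label{eq:B}
\gen{\bar x_1,\dots,\bar x_{d-1}}\cap\gen{\bar x_d}=1
\quad\text{whenever }\gen{\bar x_1,\dots,\bar x_d}=Q.
\end{equation}
In particular, $S$ is as in \S\ref{sec:lie}. We omit the bars from $x$, $y$ and $z$ below.

\smallskip
\textsl{Suppose that $d\ge3$.} Then $Q\cap O$ is not cyclic, so $O$ is $\sym4$ or dihedral, where $\cyc2^2$ counts as dihedral. Subgroups of $\sym4\times\gen\varphi$ which project onto $\alt4$ or $\sym4$ are $2$-generated. So if $O=\sym4$, the projection of $Q$ lies in a dihedral subgroup of $O$. In all cases it follows that $Q=\gen{x,y,z}$, where $\gen z\neq1$ is normal with abelian quotient and $x\in O$ is an involution inverting $z$. Thus $d=3$.

The commutators $[x,y]$ and $[x,yz]$ lie in $\gen z$, so they are trivial by \eqref{eq:B}. Hence $z^2=1$ and $Q$ is abelian. Then $y^2=(yz)^2$ lies in $\gen{x,y}\cap\gen{yz}=1$, so $Q\cong\cyc2^3$. Consequently $Q\cap O\cong\cyc2^2$, the order of $D$ is even, and $S$ has type $A_{r-1}^\pm$ with $r\ge4$ or $D_r^\pm$.

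As $\Out(S)$ has no subgroup $\cyc2^4$, every involution of $\overline C$ lies in $Q$. Since $Q$ is central in $\overline C$, the elements of even order generate $\overline C$. Let $\bar c$ be one of them, and let $\bar x_2$ be the involution in $\gen{\bar c}$. Choose $\bar x_1\in(Q\cap O)\setminus\gen{\bar x_2}$, taking it outside $D$ in type $A_{r-1}^\pm$. Lemma~\ref{lem:nonsplit} gives $c\in\bar c$ commuting with a non-split $a_1\in\bar x_1$. Let $a_2\in\bar x_2$ be a power of $c$. Then $c$ centralises the stem $(a_1,a_2)$, so $\bar c$ is good.

\smallskip
\textsl{Suppose that $d=2$.} Call an element of $Q$ \textsl{admissible} if it belongs to a generating pair. We use two observations.
\begin{itemize}
\item[(a)] An element of $\overline C$ which is a power of an admissible element is good. Indeed, each admissible coset contains a stem, by Lemma~\ref{lem:basic}(i).
\item[(b)] If $e\in E$ is admissible and some $u\in C_S(E)$ has $u^{|e|}\ne1$, then all elements of $\overline C\cap E$ are good. Indeed, they centralise the non-split element $eu$.
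\end{itemize}
The group $C_S(E)$ contains the image of the $\mathbb F_p$-points of $\tG^\Gamma$, and so a copy of ${\rm SL}_2(p)$ or ${\rm PSL}_2(p)$. It thus has elements of orders $2$ and $3$, and $u$ exists in (b) whenever $|e|\le4$.

First assume that $Q/(Q\cap D)$ is cyclic, so that some $z\in D\setminus\{1\}$ is admissible. Lemma~\ref{lem:nonsplit}(i) shows that all of $\overline C$ is good in type $D_r^\pm$, and in type $A_{r-1}^\pm$ when $\gen z\ne D$. In the remaining cases $D=\gen z$ and $E$ is abelian. Then $Q=D{:}\gen e$ for some $e\in E$, and $\overline C=(\overline C\cap D)(\overline C\cap E)$. By (a), it is enough to find $u$ as in (b).

By \eqref{eq:B}, we have $e^k=1$ whenever $(ez)^k=e^k$. Hence $|e|$ divides $|D|\phi(|D|)$, where $\phi$ is Euler's function, and $|e|\le3$ if $|D|\le3$. This leaves type $A_{r-1}^\pm$ with $r\ge4$. Choose an odd prime $\ell$ with $r/2<\ell<r$. Since $|D|$ divides $r$, the prime $\ell$ does not divide $|D|\phi(|D|)$. On the other hand, $\ell$ divides the order of $C_S(E)$, because $\tG^\Gamma$ has type $B_{\lfloor r/2\rfloor}$ or $C_{\lfloor r/2\rfloor}$. So we may take $u$ of order $\ell$.

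Now assume that $Q/(Q\cap D)$ is not cyclic. There is an admissible $z\in O\setminus D$, of order $2$, $3$ or $4$. If $|z|$ is coprime to $|D|$, we may conjugate $L$ so that $z\in\Gamma$. Then $C_D(z)=1$, so $\overline C\le E$ and (b) applies with $e=z$. If $|z|=2$ and $|D|$ is even, Lemma~\ref{lem:nonsplit}(ii) applies.

Finally, let $|z|=4$, so that $S$ has type $D_r^+$ with $r$ even and $\Out(S)=O\times\gen\varphi$. If $Q$ projects onto $\sym4$, then $Q=\sym4\times\gen{\varphi^k}$ for some $k$. A transposition is then admissible, and we are in the previous case. Otherwise, after conjugating, $Q\le\gen z{:}(\gen\gamma\times\gen\varphi)$. So $Q=\gen z{:}\gen e$ with $e\in E$, and $\overline C=(\overline C\cap\gen z)\times\gen\varphi$. Since $(ez)^4=e^4$, we have $e^4=1$ by \eqref{eq:B}. Observations (a) and (b) finish the proof.
\end{proof}

\section{Connectedness}\label{sec:conn}

We prove Theorem~\ref{thm:main} by induction on $|G|$. The inductive step depends on whether $G$ has an abelian minimal normal subgroup.

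\subsection{Abelian minimal normal subgroups}

The next lemma extends the result of \cite{DSL}. A version for rank graphs appears in \cite{LN}.

\begin{lemma}\label{lem:abelian}
Let $d\ge d(G)$ and let $N$ be an abelian minimal normal subgroup of $G$. If $\Sigma(G/N)$ is connected, then so is $\Sigma(G)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(ii), it suffices to join any two generating tuples $(g_i)$ and $(g_in_i)$ with $n_i\in N$. Identify the lifts of $(g_iN)$ with $N^d$. A lift fails to generate $G$ exactly when it generates a complement to $N$. If complements exist, they are parametrised by the group of derivations $G/N\to N$. So the non-generating lifts form a subset $Y\subseteq N^d$ which is empty or a coset of a subgroup.

First suppose that the two tuples differ in at most two entries. Call these entries $g$ and $h$, fix the others, and let $Y'\subseteq N^2$ be the corresponding slice of $Y$. If $Y'$ does not project onto one of the factors, some value of that entry is compatible with all values of the other, and the tuples are joined. Otherwise Goursat's lemma gives epimorphisms $f_1,f_2\colon N\to J$ and $0\ne j\in J$ with
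\[
Y'=\{(n,n'):f_1(n)=f_2(n')+j\}.
\]
If $|J|\ge3$, any two values of the first entry are compatible with a common value of the second, and again the tuples are joined.

If $|J|=2$, the generating pairs are those with $f_1(n)=f_2(n')$, and two pairs for which this value agrees are joined. As $N$ is not a union of two proper subgroups, there is $n\in N$ with $f_1(n)\ne0$ and $f_2((n^{-1})^h)\ne0$. Then $gn$ and $n^{-1}h$ form a generating pair with product $gh$. The swaps
\[
(g,h)\to(g,gh)\to(gn,gh)\to(gn,n^{-1}h)
\]
join the two classes.

In general, choose two positions in which the tuples differ. Consider the three tuples obtained from $(g_i)$ by changing one or both of these entries to those of $(g_in_i)$. They cannot all lie in $Y$, since $Y$ is a coset and does not contain $(g_i)$. So one of them generates $G$. It is joined to $(g_i)$ by the above, and we conclude by induction on the number of differing entries.
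\end{proof}

\subsection{Non-abelian minimal normal subgroups}\label{sec:crown}

Let $L$, $A$ and $C$ be as in \S\ref{sec:mono}. Let $K$ be a $d$-generated group, and let $\kappa\colon K\to L/A$ be an epimorphism which does not lift to an epimorphism $K\to L$. For $k\ge1$, put
\[
G_k=\{(g,l_1,\dots,l_k)\in K\times L^k: l_iA=g^\kappa\text{ for all }i\}.
\]
We write a $d$-tuple in $G_k$ as $(\eta;\omega_1,\dots,\omega_k)$, with $\eta\in K^d$ and $\omega_i\in L^d$. The following criterion is essentially due to Dalla Volta and Lucchini \cite{DVL2}.

\begin{lemma}\label{lem:criterion}
The tuple $(\eta;\omega_1,\dots,\omega_k)$ generates $G_k$ if and only if $\eta$ generates $K$ and the $\omega_i$ are generating tuples of $L$ lying in distinct $C$-orbits.
\end{lemma}

\begin{proof}
The conditions are clearly necessary. Suppose they hold, and let $H$ be the subgroup generated. Each projection of $H\cap A^k$ is normal in $L$. It is non-trivial, as otherwise $\kappa$ would lift, so it equals $A$.

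If $H\cap A^k\ne A^k$, then its projection to some pair of coordinates $i\neq j$ is proper, since $A$ is perfect. As $A$ is minimal normal in $L$, this projection is the graph of some $c\in\Aut(A)$. Then $l_j=l_i^c$ for every element of $H$. Hence $c\in C$ and $\omega_j=\omega_i^c$, a contradiction. Thus $A^k\le H$ and $H=G_k$.
\end{proof}

\begin{lemma}\label{lem:crown}
If $\Sigma(K)$ is connected and $d(G_k)\le d$, then $\Sigma(G_k)$ is connected.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(i), the number $m$ of $C$-orbits on $\Omega_\xi$ is independent of $\xi$. By Lemma~\ref{lem:criterion}, we have $k\le m$ and $d(G_m)\le d$. As $G_k$ is a quotient of $G_m$, we may assume that $k=m$.

Every generating tuple of $G_m$ now lists exactly one member of each $C$-orbit on the relevant $\Omega_\xi$. The group $W=C\wr\sym m$ acts on $G_m$ by automorphisms which are trivial on $K$, and it is regular on each fibre over $\Sigma(K)$. Let $\Sigma_0$ be a component of $\Sigma(G_m)$ and $W_0$ its stabiliser in $W$. Since $\Sigma_0$ meets every fibre, it suffices to show that $W_0=W$. Note that $A^m\le W_0$, by Lemma~\ref{lem:basic}(iii).

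Take $\xi$ as in Proposition~\ref{prop:mono}(i), and a vertex $(\eta;\omega_1,\dots,\omega_m)$ of $\Sigma_0$ with $\eta^\kappa=\xi$. Suppose that $\alpha\in\Omega_\xi$ is adjacent to $\omega_i$. If $\alpha\in\omega_i^C$, replace $\omega_i$ by $\alpha$. Otherwise $\omega_j=\alpha^c$ for some $j\ne i$ and $c\in C$, and we replace $\omega_i$ by $\alpha$ and $\omega_j$ by $\omega_i^c$. In either case the result generates $G_m$, and only one of its $d$ entries has changed. It therefore lies in $\Sigma_0$.

This has two consequences, in view of Proposition~\ref{prop:mono}(i). First, the image of $W_0$ in $\sym m$ contains the transposition $(i\;j)$ whenever $\omega_i^C$ and $\omega_j^C$ contain adjacent tuples. These transpositions form a connected graph, so $W_0$ maps onto $\sym m$. Secondly, by repeating the replacement and conjugating by $A^m$, we obtain a vertex of $\Sigma_0$ over $\eta$ whose first coordinate is any prescribed member of $\Omega_\xi$.

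Applying the second fact to $\omega_1^c$, we see that for each $c\in C$ some element of $W_0$ fixes the index $1$ and has first component $c$. Hence
\[
C_1=\{c\in C:(c,1,\dots,1)\in W_0\}
\]
is a normal subgroup of $C$ containing $A$.

Let $c\in C$ centralise the stem of a generating tuple $\alpha$ of $L$. By Lemma~\ref{lem:basic}, there is a vertex of $\Sigma_0$ lying over the image of $\alpha$ in $L/A$. One of its coordinates, say the $i$th, equals $\alpha^{c'}$ for some $c'\in C$. The element of $W$ which acts as $c^{c'}$ in coordinate $i$ and trivially elsewhere fixes the first $d-1$ entries of this vertex. So it lies in $W_0$. As $W_0$ is transitive on the indices, $C_1$ contains a conjugate of $c$, and thus $c$ itself.

Proposition~\ref{prop:mono}(ii) now gives $C_1=C$. Therefore $C^m\le W_0$ and $W_0=W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G\ne1$, and assume that the theorem holds for smaller groups. By Lemma~\ref{lem:abelian}, we may suppose that all minimal normal subgroups of $G$ are non-abelian. Their centralisers then intersect trivially. Choose one of them, $N$, so that $L=G/C_G(N)$ has maximal order. The image $A$ of $N$ is the unique minimal normal subgroup of $L$.

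We claim that the kernel of any epimorphism $\pi\colon G\to L$ is the centraliser of a minimal normal subgroup. If it contained no such centraliser, the image of each would contain $A$. Taking iterated commutators, the image of their intersection would contain $A$ too, which is absurd. So $\ker\pi$ contains some $C_G(N')$, and equality holds by the choice of $N$.

Let $\pi_1,\dots,\pi_k$ represent the $C$-orbits of epimorphisms $G\to L$ which lift the natural map $G\to L/A$. Their kernels are distinct, so $\ker\pi_i=C_G(N_i)$ for distinct minimal normal subgroups $N_i$. Thus $\pi_i$ maps $N_i$ isomorphically onto $A$, and is trivial on $N_j$ for $j\ne i$.

Put $K=G/(N_1\times\dots\times N_k)$. The induced map $\kappa\colon K\to L/A$ does not lift to an epimorphism onto $L$, because no $\pi_i$ factors through $K$. The quotient map and the $\pi_i$ embed $G$ in $G_k$, and the two groups have the same order. Since $\Sigma(K)$ is connected by induction, Lemma~\ref{lem:crown} completes the proof.
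\end{proof}

\begin{proof}[Proof of Corollary~\ref{corr:main}]
Part (i) is immediate. For (ii), the edges of the graph arise from the vertices of $\Sigma_{a+b}(G)$, and a swap preserves either the first $a$ entries or the last $b$.

For (iii), let $\widehat F$ be the free profinite group, and let $G$ be its quotient by the intersection of all open normal subgroups of index at most $k$. Then $\Aut(G)$ acts regularly on the vertices of $\Sigma_d(G)$. By Theorem~\ref{thm:main}, it is generated by the automorphisms which fix the images of all but one of the $x_i$. Each of these lifts to an automorphism of $\widehat F$ of the same kind, by Lemma~\ref{lem:gas}, compactness and the Hopfian property of $\widehat F$. Since $\Aut(\widehat F)$ is the inverse limit of the groups $\Aut(G)$, the result follows.
\end{proof}

\begin{remark}
Lucchini and Nemmi \cite[\S2]{LN} quote a preprint of Burness, Guralnick and Harper according to which, for all $x,y\in\Aut(S)$ with $x\ne1$, some element of $yS$ generates $\gen{S,x,y}$ together with $x$. We have not used this statement. With it, Lemma~\ref{lem:ascent} would follow directly from Theorem~\ref{thm:class}, and Lemma~\ref{lem:nonsplit} would be unnecessary.
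\end{remark}

\begin{thebibliography}{99}

\bibitem{AL} C.~Acciarri and A.~Lucchini. Graphs encoding the generating properties of a finite group. \textit{Math. Nachr.}, 293, 2020. arXiv:1707.08348.

\bibitem{AS} M.~Aschbacher and L.~Scott. Maximal subgroups of finite groups. \textit{J. Algebra}, 92:44--80, 1985.

\bibitem{ASe} M.~Aschbacher and G.~M. Seitz. Involutions in Chevalley groups over fields of even order. \textit{Nagoya Math. J.}, 63:1--91, 1976.

\bibitem{BGH} T.~C. Burness, R.~M. Guralnick, and S.~Harper. The spread of a finite group. \textit{Ann. of Math.}, 193:619--687, 2021.

\bibitem{CLN} M.~Costantini, A.~Lucchini, and D.~Nemmi. Abelian supplements in almost simple groups. \textit{Forum Math. Sigma}, 13, 2025.

\bibitem{CL1} E.~Crestani and A.~Lucchini. The graph of the generating $d$-tuples of a finite soluble group and the swap conjecture. \textit{J. Algebra}, 376:79--88, 2013.

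\bibitem{CL2} E.~Crestani and A.~Lucchini. The non-isolated vertices in the generating graph of a direct powers of simple groups. \textit{J. Algebraic Combin.}, 37:249--263, 2013.

\bibitem{DVL1} F.~Dalla Volta and A.~Lucchini. Generation of almost simple groups. \textit{J. Algebra}, 178:194--223, 1995.

\bibitem{DVL2} F.~Dalla Volta and A.~Lucchini. Finite groups that need more generators than any proper quotient. \textit{J. Austral. Math. Soc. Ser. A}, 64:82--91, 1998.

\bibitem{DL} E.~Detomi and A.~Lucchini. Probabilistic generation of finite groups with a unique minimal normal subgroup. \textit{J. Lond. Math. Soc.}, 87:689--706, 2013.

\bibitem{DSL} M.~Di Summa and A.~Lucchini. The swap graph of the finite soluble groups. \textit{J. Algebra}, 447, 2016.

\bibitem{Faw} J.~B. Fawcett. The base size of a primitive diagonal group. \textit{J. Algebra}, 375:302--321, 2013.

\bibitem{FG} J.~Fulman and R.~Guralnick. Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements. \textit{Trans. Amer. Math. Soc.}, 364:3023--3070, 2012.

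\bibitem{Gas} W.~Gasch\"utz. Zu einem von B.~H. und H.~Neumann gestellten Problem. \textit{Math. Nachr.}, 14:249--252, 1955.

\bibitem{GLS} D.~Gorenstein, R.~Lyons, and R.~Solomon. \textit{The Classification of the Finite Simple Groups, Number 3}. American Mathematical Society, 1998.

\bibitem{LP} M.~Lee and A.~Pisani. The Saxl hypergraph of a permutation group. arXiv preprint, May 2025.

\bibitem{LN} A.~Lucchini and D.~Nemmi. On the connectivity of the generating and rank graphs of finite groups. arXiv:2405.16427, 2024.

\bibitem{MQR} N.~E. Menezes, M.~Quick, and C.~M. Roney-Dougal. The probability of generating a finite simple group. \textit{Israel J. Math.}, 198:371--392, 2013.

\bibitem{Ree} R.~Ree. A theorem on permutations. \textit{J. Combin. Theory Ser. A}, 10:174--175, 1971.

\bibitem{Rom} V.~A. Roman'kov. The Tennant--Turner swap conjecture. \textit{Algebra and Logic}, 34, 1995.

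\bibitem{Row} P.~Rowley. Finite groups admitting a fixed-point-free automorphism group. \textit{J. Algebra}, 174:724--727, 1995.

\bibitem{St} R.~Steinberg. Endomorphisms of linear algebraic groups. \textit{Mem. Amer. Math. Soc.}, 80, 1968.

\bibitem{TT} R.~F. Tennant and E.~C. Turner. The swap conjecture. \textit{Rocky Mountain J. Math.}, 22:1083--1095, 1992.

\end{thebibliography}

\end{document}
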